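\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\def\Span{{\operatorname{Span}}}
\def\ad{{\operatorname{ad}}}
\def\GL{{\operatorname{GL}}}
\def\Fp{{\mathbb{F}_p}}

\begin{document}

\title[Finitely generated amenable division rings]{Amenability of division rings, finite generation and intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic we construct an infinite division ring which is generated by two elements as a ring, and over which every non-zero module is exhaustively amenable. Its center may contain any given countable field of that characteristic, and there are continuum many examples. Each is obtained by inverting one element of a two-generated simple principal ideal domain of intermediate growth. This growth can be brought arbitrarily close to $\exp(\sqrt n)$, which is optimal for rings of this type. Finally, we show that the division rings themselves contain noncommutative free subalgebras.
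\end{abstract}

\maketitle

\section{Introduction}

F{\o}lner's condition makes sense for an algebra once cardinality is replaced by dimension. The resulting theory has been developed by Elek \cite{Elek}, Gromov \cite{Gromov} and Bartholdi \cite{Bar1}, among others. As with groups, a basic problem is to understand which finitely generated simple objects can be amenable.

We use the terminology of Bell and Greenfeld \cite{BG}. Let $A$ be an algebra over a field $L$, let $V\leq A$ be a finite-dimensional subspace and let $\varepsilon>0$. A finite-dimensional subspace $Z$ of a right $A$-module $M$ is \emph{$(V,\varepsilon)$-invariant} if
$$\dim_L ZV<(1+\varepsilon)\dim_L Z.$$
The module $M$ is \emph{exhaustively amenable} if, for all $V$ and $\varepsilon$, every finite-dimensional subspace of $M$ lies in a $(V,\varepsilon)$-invariant one. Left modules are treated symmetrically. Among the notions of amenability for algebras compared in \cite{BG}, all follow from the requirement that every non-zero module be exhaustively amenable.

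The first infinite finitely generated simple amenable groups were found by Juschenko and Monod \cite{JM}, and they come from minimal subshifts. Bell and Greenfeld \cite{BG} proved a counterpart for the simple convolution algebras of these subshifts, and Bartholdi \cite{Bar2} obtained one for Lie algebras. Convolution algebras, however, have many idempotents and one-sided ideals. Our subject is the strongest form of simplicity, that of a division ring.

Amenable division rings are plentiful: Elek \cite{Elek} showed that an amenable domain has an amenable division ring of fractions. But the standard examples are finitely generated only when inversion is allowed as an operation. A field which is finitely generated as a ring is finite, and the corresponding question for division rings is known as Latyshev's problem (see \cite[Remark~5.12]{BB}). Goodearl and Letzter \cite{GL} proved that Weyl skew fields and the skew fields of quantum affine spaces are never affine over their base field. They asked whether a skew rational function field $E(t;\sigma,\delta)$ can ever be affine. The recent counterexample to the Kurosh problem \cite{Kurosh} is an infinite-dimensional division algebra of characteristic zero which is affine over its center. To our knowledge, no infinite-dimensional affine division algebra has been shown to be amenable.

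Our main result provides such algebras, and they are even finitely generated as rings.

\begin{thm}\label{main}
Let $k$ be a countable field of characteristic $p>0$. There is a division $k$-algebra $D$ such that:
\begin{enumerate}
\item $D$ is generated by two elements as a ring;
\item $D$ is infinite-dimensional over its center;
\item every non-zero left or right $D$-module is exhaustively amenable, with any central subfield of $D$ as the base field.
\end{enumerate}
There are $2^{\aleph_0}$ pairwise non-isomorphic division rings with these properties.
\end{thm}

Amenability will follow from a growth estimate. An algebra is \emph{locally finite} if its affine subalgebras are finite-dimensional.

\begin{thm}\label{structure}
Let $\omega\colon\mathbb N\to\mathbb R$ tend to infinity. The division ring in Theorem \ref{main} can be taken to be $D=R[t^{-1}]$ with $R=E[t;\delta]$, where:
\begin{enumerate}
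\item $E$ is a locally finite division algebra over a field $K\supseteq k$, and $\delta$ is a $K$-linear derivation;
\item $R$ is a simple principal ideal domain with a unique simple left module, and is generated as a ring by $t$ and one element $e\in E$;
\item for $V=\Span_{\Fp}\{1,e,t\}$ and all large $n$,
$$2^{\lfloor\sqrt n\rfloor}\leq\dim_{\Fp}V^n\leq\exp\big(\omega(n)\sqrt n\,\big).$$
\end{enumerate}
\end{thm}

Thus Latyshev's problem has an infinite example among the quotient rings of domains of subexponential growth. The field $E(t;\delta)$ in the question of Goodearl and Letzter can be affine even when $E$ is locally finite over its center. The lower bound in (3) is unavoidable for rings of this form (Lemma \ref{growthR}).

Inverting $t$ changes the growth completely.

\begin{thm}\label{free}
In these division rings, $t^{-1}$ and $t^{-1}e$ generate a free $K$-algebra of rank two. In particular, $D$ has exponential growth.
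\end{thm}

The rings involved form the following tower:
$$K\ \subset\underbrace{E}_{\text{locally finite}}\subset\underbrace{R=E[t;\delta]}_{\text{intermediate growth}}\subset\underbrace{D=R[t^{-1}]}_{\text{amenable division ring}}.$$

The construction draws on three earlier ideas. Cozzens \cite{Coz} observed that a differential polynomial ring has only one simple module when enough differential equations are solvable in its coefficient field. In such a case one extra element generates the whole quotient ring, as noted in \cite[\S2]{GL}. Resco and Small \cite{RS} used derivations in characteristic $p$ to put an infinite algebraic field extension inside an affine algebra. Finally, P.~Hall \cite{Hall} stored central elements of a group in commutators of distant conjugates of one generator.

The difficulty is to solve all linear differential equations in $E$ while keeping $E$ both locally finite and finitely generated as a differential ring. We adjoin solutions in commuting variables and realize the derivation as the commutator with an element of a Weyl algebra. We then perturb that element so that the solutions appear as commutators of high derivatives of $e$. In characteristic $p$ the Weyl algebra is finite over its center, so the process can be repeated.

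The paper is organized as follows. In \S\ref{sec:ore} we reduce the problem to the construction of $E$. The perturbation is carried out in \S\ref{sec:weyl}. We prove Theorems \ref{main} and \ref{structure} in \S\ref{sec:limit}, and Theorem \ref{free} in \S\ref{sec:free}.

\textit{Conventions and terminology}. Rings are associative and unital, and have characteristic $p$ unless otherwise stated. We write $[a,b]=ab-ba=(\ad\, a)(b)$. Derivations act on matrices entrywise. For a subspace $W$ containing $1$, the span of the products of $n$ elements of $W$ is denoted by $W^n$.

\section{Differential polynomial rings}\label{sec:ore}

Let $\delta$ be a derivation of a ring and let $e$ be an element of that ring. We write $\langle e\rangle_\delta$ for the sub\emph{ring} generated by $e,\delta e,\delta^2e,\dots$. We measure its size by
$$U_n=\Span_{\Fp}\Big\{(\delta^{j_1}e)\cdots(\delta^{j_r}e)\ \Big|\ r\geq0,\ \sum_i(j_i+1)\leq n\Big\},\qquad\gamma_\delta(n)=\dim_{\Fp}U_n.$$

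If $E$ is a division ring with a derivation $\delta$, then $R=E[t;\delta]$ is the ring of polynomials in $t$ with $ta=at+\delta a$ for $a\in E$. It is a left and right principal ideal domain, so it has a division ring of fractions $D=E(t;\delta)$. The simple left module $R/Rt$ is $E$, with $t$ acting as $\delta$.

\subsection{Finite generation}

We call $(E,\delta)$ \emph{linearly closed} if for every $n$ and every $g\in M_n(E)$ there is $Y\in\GL_n(E)$ with $\delta Y=Yg$. Parts (1) and (2) below are versions of the observations of \cite{Coz} and \cite{GL}.

\begin{lem}\label{closed}
Suppose that $(E,\delta)$ is linearly closed.
\begin{enumerate}
\item Every left $R$-module of finite dimension over $E$ is a direct sum of copies of $R/Rt$. The ring $R$ is simple and has a unique simple left module.
\item $D$ is generated as a ring by $R$ and $t^{-1}$.
\item If $E=\langle e\rangle_\delta$, then $R$ is generated as a ring by $e$ and $t$, and $D$ is generated as a ring by two elements.
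\end{enumerate}
\end{lem}

\begin{proof}
(1) Write an $E$-basis of the module as a column $\xi$, and let $t\xi=-g\xi$. Choose an invertible $Y$ with $\delta Y=Yg$. Then $t(Y\xi)=(\delta Y-Yg)\xi=0$, so $Y\xi$ is a basis annihilated by $t$.

A simple module has the form $R/Rx$ with $x\neq0$. It is therefore finite-dimensional over $E$, and isomorphic to $R/Rt$. A proper ideal $I$ annihilates some simple module. Hence it annihilates every $R/Rt^n$, and $I\subseteq\bigcap_nRt^n=0$.

(2) Let $S$ be the ring generated by $R$ and $t^{-1}$. Then $S\otimes_RR/Rt=S/St=0$. By (1), $S/Sx=S\otimes_RR/Rx=0$ for every non-zero $x\in R$. Thus $x^{-1}\in S$, and $S=D$.

(3) The first assertion follows from $\delta^je=(\ad\,t)^je$. Take $g=\left(\begin{smallmatrix}0&e\\0&0\end{smallmatrix}\right)$, and let $(a,b)$ be a row of $Y$ with $a\neq0$. Then $\delta a=0$ and $\delta b=ae$, so $f=a^{-1}b$ satisfies $\delta f=e$. The ring generated by $t$ and $f+t^{-1}$ contains their commutator $e$. It therefore contains $R$, and in particular $f$. So it contains $t^{-1}$ and equals $D$.
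\end{proof}

\subsection{Growth and amenability}

The next lower bound is of the kind found by Smith \cite{Smith} for enveloping algebras.

\begin{lem}\label{growthR}
Let $E$ be an infinite-dimensional, locally finite division $K$-algebra with a $K$-linear derivation $\delta$, and suppose that $E=\langle e\rangle_\delta$. For $V=\Span_{\Fp}\{1,e,t\}\leq R$ we have
$$2^{\lfloor\sqrt n\rfloor}\leq\dim_{\Fp}V^n\leq(n+1)\gamma_\delta(n).$$
\end{lem}

\begin{proof}
Both $eU_n$ and $\delta U_n$ lie in $U_{n+1}$. By induction, $V^n\subseteq\sum_{i=0}^nU_nt^i$, which gives the upper bound.

Put $e_j=\delta^je\in V^{j+1}$, and let $E_j$ be the $K$-algebra generated by $e_0,\dots,e_{j-1}$. This is a finite-dimensional division algebra. If $e_j\in E_j$, then $E_j$ contains $e$ and is $\delta$-stable, so $E_j=E$, which is impossible. Hence the sum $E_j+E_je_j$ is direct. By induction on $r$, the $2^r$ products $e_0^{i_0}\cdots e_{r-1}^{i_{r-1}}$ with exponents in $\{0,1\}$ are linearly independent. They all lie in $V^{r^2}$.
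\end{proof}

The passage to fractions is essentially Elek's argument \cite{Elek}.

\begin{lem}\label{amen}
Let $D$ be an infinite-dimensional division algebra over a field $L$. Let $W\leq D$ be a finite-dimensional subspace containing $1$ such that $\dim_LW^n$ grows subexponentially. Suppose that for every finite-dimensional $V\leq D$ there are $0\neq a\in D$ and $c\geq1$ with $aV\subseteq W^c$. Then every non-zero right $D$-module is exhaustively amenable.
\end{lem}

\begin{proof}
Put $d_n=\dim_LW^n$. The hypothesis implies that $d_n\to\infty$. Fix $V$ and $\varepsilon$, with $a,c$ as above, and let $N\leq D$ be finite-dimensional. The space $Z=W^na+N$ satisfies
$$\dim_LZ\geq d_n,\qquad\dim_LZV\leq d_{n+c}+\dim_LNV.$$
Subexponential growth gives $\liminf_nd_{n+c}/d_n=1$, so $Z$ is $(V,\varepsilon)$-invariant for a suitable $n$.

A non-zero module is a direct sum of copies of $D$. Any finite-dimensional subspace of it lies in a finite sum $N\oplus\dots\oplus N$ for some $N$, and hence in the $(V,\varepsilon)$-invariant space $Z\oplus\dots\oplus Z$.
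\end{proof}

\section{Weyl algebras and differential equations}\label{sec:weyl}

\subsection{Stages}

We shall build $E$ inside an increasing union of finite-dimensional division algebras. At each step, a sequence of central indeterminates leaves room to alter the high derivatives of $e$.

Let $K$ be a countable field and let $\Delta$ be a finite-dimensional division $K$-algebra. For central indeterminates $u_0,u_1,\dots$, put
$$P_m=\Delta[u_0,\dots,u_m],\qquad P=\bigcup_mP_m.$$
An element $\tau\in P_0$ determines the $K$-linear derivation
\begin{equation}\label{delta}
\delta=\ad\,\tau+\sum_{j\geq0}u_{j+1}\frac{\partial}{\partial u_j}
\end{equation}
of $P$. It satisfies $\delta u_j=u_{j+1}$ and $\delta P_m\subseteq P_{m+1}$. A \emph{stage} is a quadruple $\mathcal S=(K,\Delta,\tau,e)$ with $\tau,e\in P_0$ such that
$$u_1\in\langle e\rangle_\delta.$$
For example, $(k,k,0,u_0)$ is a stage.

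Let $\mathcal S'=(K',\Delta',\tau',e')$ be another stage, with its own indeterminates $v_0,v_1,\dots$ and derivation $\delta'$. We say that $\mathcal S'$ \emph{extends $\mathcal S$ at depth} $m\geq1$ if $K\subseteq K'$, the ring $P_m$ is a $K$-subalgebra of $\Delta'$, $e'=e$, and $\delta'=\delta$ on $P_{m-1}$. Since $\delta^je\in P_j$, this implies
\begin{equation}\label{agree}
\delta'^{\,j}e=\delta^je\qquad(0\leq j\leq m).
\end{equation}

\subsection{Recovering central elements from commutators}

Fix a stage $\mathcal S$. Let $y_1,\dots,y_s$ be further central indeterminates, and put
$$F_m=K(y_1,\dots,y_s,u_0,\dots,u_m),\qquad F=\bigcup_mF_m.$$
Tensor products below are over $K$. The ring $\Delta\otimes F_m$ is a central localization of a polynomial ring over $\Delta$. It is thus a domain of finite dimension over $F_m$, and so a division ring.

Choose any $\phi_1,\dots,\phi_s\in F$ with $\phi_1=1$. Extend $\delta$ to $\Delta\otimes F$ by adding $\sum_a\phi_a\,\partial/\partial y_a$ to \eqref{delta}, so that $\delta y_a=\phi_a$. The following proposition is the heart of the paper. It is important that its constant $C$ does not depend on $m$.

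\begin{prop}\label{absorb}
There is a constant $C$ such that, for every sufficiently large $m$, some stage $\mathcal S'$ extends $\mathcal S$ at depth $m$ and satisfies:
\begin{enumerate}
\item $\Delta\otimes F_m\subseteq\Delta'$, and $\delta'=\delta$ on $\Delta\otimes F_{m-1}$;
\item $\phi_1,\dots,\phi_s\in\langle e\rangle_{\delta'}$;
\item the first three derivatives of $u_m$ lie in $\Delta'$, and $[u_m,\delta'^{\,3}u_m]=1$;
\item $\gamma_{\delta'}(n)\leq\exp(C\sqrt n)$ for all $n\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $l\geq1$ such that $\phi_1,\dots,\phi_s\in F_l$ and $u_1$ lies in the ring generated by $e,\delta e,\dots,\delta^le$. Let $m\geq l+2s+3$.

\medskip
\textit{Step 1: the new stage}. Form the Weyl algebra $B$ over $\Delta$ with variables $y_1,\dots,y_s,u_0,\dots,u_{m+1}$ and dual generators $\eta_1,\dots,\eta_s,\partial_0,\dots,\partial_{m+1}$. Thus
$$[\eta_a,y_a]=[\partial_j,u_j]=1,$$
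all other pairs of these generators commute, and they all commute with $\Delta$. The ring $B$ is an iterated Ore extension of $\Delta$, hence a domain. The $p$-th powers of the generators are central, and $B$ is a finite module over the polynomial $K$-algebra which they generate.

Let $K'$ be the field of fractions of that polynomial algebra, and let $\Delta'$ be the corresponding central localization of $B$. Then $K'$ is countable and infinite, and $\Delta'$ is a finite-dimensional division $K'$-algebra. It contains $\Delta\otimes F_{m+1}$, on which $\ad\,\eta_a$ and $\ad\,\partial_j$ act as $\partial/\partial y_a$ and $\partial/\partial u_j$.

Write $y_0=v_0$ and $\phi_0=v_1$, and put $j_a=m-2a$ for $0\leq a\leq s$. The pairs $\{j_a-1,j_a\}$ are disjoint, and their members are greater than $l$. Define $\tau'\in\Delta'[v_0]$ by
\begin{equation}\label{tau}
\tau'=\tau+\sum_{j=0}^mu_{j+1}\partial_j+\sum_{a=1}^s\phi_a\eta_a
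\ +\ y_1\partial_m\partial_{m+1}+\sum_{a=0}^sy_au_{j_a-1}u_{j_a},
\end{equation}
and let $\delta'=\ad\,\tau'+\sum_jv_{j+1}\,\partial/\partial v_j$.

On $\Delta\otimes F_{m-1}$, the first three terms of \eqref{tau} induce $\delta$, and the last two induce zero. This proves (1), and hence \eqref{agree}. Note that $\delta'y_a=\phi_a$ for all $0\leq a\leq s$.

\medskip
\textit{Step 2: the ring generated by $e$}. Let $A=\langle e\rangle_{\delta'}$. By \eqref{agree} and the choice of $l$, we have $u_1\in A$. Differentiating gives $u_1,\dots,u_m\in A$. From \eqref{tau},
\begin{equation}\label{turn}
\delta'u_m=u_{m+1}+y_1\partial_{m+1},\qquad\delta'u_{m+1}=y_1\partial_m,\qquad\delta'\partial_{m+1}=-\partial_m.
\end{equation}
Since $\delta'y_1=1$, it follows that
$$\delta'^{\,2}u_m=y_1\partial_m+\partial_{m+1}-y_1\partial_m=\partial_{m+1},\qquad\delta'^{\,3}u_m=-\partial_m.$$
This proves (3) and shows that $\partial_{j_0}=\partial_m\in A$.

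Suppose that $\partial_j\in A$, where $j=j_a$ and $0\leq a\leq s$. The terms of \eqref{tau} which involve $u_j$ or $u_{j-1}$ are $u_j\partial_{j-1}$, $u_{j-1}\partial_{j-2}$ and $y_au_{j-1}u_j$. Therefore
$$\delta'\partial_j=-\partial_{j-1}-y_au_{j-1},\qquad\delta'\partial_{j-1}=-\partial_{j-2}-y_au_j.$$
So $A$ contains $b=\partial_{j-1}+y_au_{j-1}$, together with
$$\delta'b=(-\partial_{j-2}-y_au_j)+\phi_au_{j-1}+y_au_j=\phi_au_{j-1}-\partial_{j-2}.$$
As $j-1>l$, the element $\partial_{j-1}$ commutes with $\phi_a$. Hence
$$[b,\delta'b]=[\partial_{j-1},\phi_au_{j-1}]=\phi_a.$$
Thus $\phi_a\in A$, and then $\partial_{j-2}=\phi_au_{j-1}-\delta'b\in A$.

By induction on $a$, all of $\phi_0,\dots,\phi_s$ lie in $A$. This proves (2). Since $\phi_0=v_1$, it also proves that $\mathcal S'=(K',\Delta',\tau',e)$ is a stage.

\medskip
\textit{Step 3: growth}. The partial derivatives with respect to $y_1,\dots,y_s,u_0,\dots,u_l$ are commuting operators on $\Delta\otimes F_l$, and their $p$-th powers vanish. Hence there is a finite-dimensional $\Fp$-subspace $W\leq\Delta\otimes F_l$ which is stable under them and contains
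$$1,\ e,\ \tau,\quad y_1,\dots,y_s,\quad\phi_1,\dots,\phi_s,\quad u_0,\dots,u_l.$$
We choose $W$ independently of $m$. The regular representation of $\Delta\otimes F_l$ embeds $W$ in a matrix ring over a finitely generated commutative ring. So $\dim_{\Fp}W^n$ is bounded by a polynomial in $n$.

Call the following elements \emph{letters}, and assign them weights:
$$
\begin{array}{c|ccccc}
\text{letter}&w\in W&u_j\ (l<j\leq m+1)&\partial_j\ (0\leq j\leq m+1)&\eta_a&v_j\\ \hline
\text{weight}&1&j&2m+3-j&2m+4&j+1
\end{array}
$$
Let $G_n$ be the $\Fp$-span of the products of letters of total weight at most $n$. We claim that $\delta'G_n\subseteq G_{n+c}$, where $c=l+2$. By the Leibniz rule it suffices to check the letters.
\begin{itemize}
\item For $w\in W$ we have
$$\delta'w=[\tau,w]+\sum_{j\leq l}u_{j+1}\frac{\partial w}{\partial u_j}+\sum_{a=1}^s\phi_a\frac{\partial w}{\partial y_a}\in G_{l+2}.$$
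\item The weight of $v_j$, or of $u_j$ with $j<m$, increases by $1$. By \eqref{turn}, the weights of $u_m$ and $u_{m+1}$ increase by at most $3$.
\item For $j>l$, the element $\delta'\partial_j$ is $-\partial_{j-1}$ plus at most one term $-y_au_{j\pm1}$, which has weight at most $m+1$. The increase is at most $1$.
\item For $j\leq l$, putting $\partial_{-1}=0$, we have
$$\delta'\partial_j=-\frac{\partial\tau}{\partial u_j}-\partial_{j-1}-\sum_{a=1}^s\frac{\partial\phi_a}{\partial u_j}\eta_a\in G_{2m+5}.$$
The increase is at most $l+2$.
\item The element $-\delta'\eta_a$ is $\sum_{i=1}^s(\partial\phi_i/\partial y_a)\eta_i+u_{j_a-1}u_{j_a}$, with the additional term $\partial_m\partial_{m+1}$ if $a=1$. It lies in $G_{2m+5}$, so the increase is at most $1$.
\end{itemize}
This proves the claim. Consequently $\delta'^{\,j}e\in G_{c(j+1)}$, and $\gamma_{\delta'}(n)\leq\dim_{\Fp}G_{cn}$.

The commutator of two letters which are not both in $W$ belongs to $W$. We can therefore reorder a product at the cost of terms of smaller weight. It follows that $G_n$ is spanned by the spaces $W^n\mu$, where $\mu$ runs over the ordered monomials of weight at most $n$ in the letters outside $W$.

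The letters $u_j,\partial_j$ have pairwise distinct positive weights, and so do the letters $v_j$. Let $q(n)$ be the total number of partitions of the integers $0,\dots,n$. Then
$$\dim_{\Fp}G_n\leq(\dim_{\Fp}W^n)\,(n+1)^s\,q(n)^2.$$
The classical bound $q(n)\leq(n+1)\exp(\pi\sqrt{2n/3})$ now gives (4), because $W$, $s$ and $c$ are independent of $m$.
\end{proof}

\subsection{Solving a linear system}

Finite dimensionality turns a linear system over $\langle e\rangle_\delta$ into a system with central unknowns.

\begin{cor}\label{solve}
Let $\mathcal S$ be a stage, let $\lambda\in K$ and let $g\in M_n(\langle e\rangle_\delta)$. There is a constant $C$ such that, for every sufficiently large $m$, some stage $\mathcal S'$ extends $\mathcal S$ at depth $m$ and satisfies:
\begin{itemize}
\item $\lambda\in\langle e\rangle_{\delta'}$;
\item $\delta'Y=Yg$ for some $Y\in\GL_n(\Delta')$ with entries in $\langle e\rangle_{\delta'}$;
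\item conclusions (3) and (4) of Proposition \ref{absorb}.
\end{itemize}
\end{cor}

\begin{proof}
Let $L=K(u_0,u_1,\dots)$. The $L$-span of $M_n(\langle e\rangle_\delta)$ in $M_n(\Delta\otimes L)$ is finite-dimensional. Choose a basis $b_1,\dots,b_d$ of it from $M_n(\langle e\rangle_\delta)$, with $b_1$ the identity matrix. Write
$$b_ig-\delta b_i=\sum_jc_{ij}b_j,\qquad c_{ij}\in L.$$
Adjoin central indeterminates $z_1,\dots,z_d$ with $\delta z_j=\sum_iz_ic_{ij}$, and put $Y=\sum_iz_ib_i$. Then
$$\delta Y=\sum_iz_i\Big(\sum_jc_{ij}b_j+\delta b_i\Big)=Yg.$$
The determinant of left multiplication by $Y$ on $M_n(\Delta\otimes L(z_1,\dots,z_d))$ is a polynomial in $z_1,\dots,z_d$ over $L$. It takes the value $1$ at $(1,0,\dots,0)$, so $Y$ is invertible.

Adjoin $d+2$ more central indeterminates, with derivatives $1,\lambda,z_1,\dots,z_d$. Apply Proposition \ref{absorb} to all $2d+2$ new indeterminates. Then $\lambda$ and the $z_i$ belong to $\langle e\rangle_{\delta'}$.

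For large $m$, the entries of $g$ and of the $b_i$ lie in the ring generated by $e,\dots,\delta^{m-1}e$, and those of $Y^{\pm1}$ lie in $\Delta\otimes F_{m-1}$. By \eqref{agree}, the entries of $Y$ lie in $\langle e\rangle_{\delta'}$. Finally, $\delta'Y=\delta Y=Yg$ by Proposition \ref{absorb}(1).
\end{proof}

\section{Finitely generated amenable division rings}\label{sec:limit}

\subsection{The coefficient ring}

\begin{prop}\label{limit}
Let $k$ be a countable field of characteristic $p$, and let $\omega(n)\to\infty$. There are a field $K\supseteq k$, a division $K$-algebra $E$, a $K$-linear derivation $\delta$ of $E$ and an element $e\in E$ such that:
\begin{enumerate}
\item $E$ is locally finite and infinite-dimensional over $K$;
\item $E=\langle e\rangle_\delta$, and $(E,\delta)$ is linearly closed;
\item $\gamma_\delta(n)\leq\exp(\omega(n)\sqrt n)$ for all large $n$.
\end{enumerate}
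\end{prop}

\begin{proof}
List all square matrices over the free algebra $\Fp\langle X_0,X_1,\dots\rangle$ as $H_0,H_1,\dots$, allowing repetitions, so that $H_i$ involves only $X_0,\dots,X_i$.

We construct stages $\mathcal S_i=(K_i,\Delta_i,\tau_i,e)$ with derivations $\delta_i$, starting from $\mathcal S_0=(k,k,0,u_0)$. Along the way we pick $\lambda_i\in K_i$ so that every element of $\bigcup_iK_i$ is eventually picked. A diagonal enumeration achieves this, since each $K_i$ is countable.

Given $\mathcal S_i$, apply Corollary \ref{solve} to $\lambda_i$ and $g_i=H_i(e,\delta_ie,\dots,\delta_i^ie)$, and let $C_i$ be the resulting constant. Choose a depth $m_i$ allowed by the corollary, so large that:
\begin{itemize}
\item $\omega(n)\geq C_i$ for all $n\geq m_i$;
\item if $i>0$, then $m_i>m_{i-1}$, and $\lambda_{i-1}$ and the entries of $Y_{i-1}$ lie in the ring generated by the elements $\delta_i^je$ with $j\leq m_i$.
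\end{itemize}
Let $\mathcal S_{i+1}$ and $Y_i$ be the stage and the matrix which the corollary provides at this depth. The second condition can be met because the previous step put those finitely many elements in $\langle e\rangle_{\delta_i}$.

Put $K=\bigcup_iK_i$ and $\Delta_\infty=\bigcup_i\Delta_i$. The field $K$ is central in $\Delta_\infty$, and each $K\Delta_i$ is finite-dimensional over $K$. So $\Delta_\infty$ is a locally finite division $K$-algebra.

The derivations $\delta_i,\delta_{i+1},\dots$ agree on $\Delta_i$ and map it into $\Delta_{i+1}$. They therefore define a $K$-linear derivation $\delta$ of $\Delta_\infty$. It agrees with $\delta_{i+1}$ on $\Delta_{i+1}$, and hence with $\delta_i$ on the ring $P_{m_i-1}$ of the stage $\mathcal S_i$. Consequently
\begin{equation}\label{stable}
\delta^je=\delta_i^je\qquad(j\leq m_i).
\end{equation}

Let $E=\langle e\rangle_\delta$. By \eqref{stable} and the choice of the depths, $E$ contains every $\lambda_i$ and the entries of every $Y_i$. Thus $E$ is a $K$-subalgebra of $\Delta_\infty$, and so it is a locally finite division algebra.

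Since $m_i\geq i$, we have $g_i=H_i(e,\delta e,\dots,\delta^ie)$. Every square matrix over $E$ is therefore some $g_i$. The matrix $Y_i$ satisfies $\delta Y_i=Y_ig_i$. It is not a zero divisor, so it is invertible over the division ring $E$. This proves (2).

In particular, every element of the infinite field $K$ is an eigenvalue of $\delta$ on $E$. Hence $\dim_KE=\infty$, which completes the proof of (1).

Finally, if $m_i\leq n\leq m_{i+1}$, then \eqref{stable} gives
$$\gamma_\delta(n)=\gamma_{\delta_{i+1}}(n)\leq\exp(C_i\sqrt n)\leq\exp(\omega(n)\sqrt n).$$
This proves (3).
\end{proof}

\subsection{The division ring}

\begin{proof}[Proof of Theorems \ref{main} and \ref{structure}]
We may assume that $\omega(n)\leq\log n$. Apply Proposition \ref{limit} to $\omega/2$, and put $R=E[t;\delta]$ and $D=E(t;\delta)$. The field $K$ is central in $D$. Lemmas \ref{closed} and \ref{growthR} give all the assertions about $R$ in Theorem \ref{structure}. They also show that $D=R[t^{-1}]$ is generated by two elements as a ring.

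The domain $R$ is simple but is not a division ring. By Kaplansky's theorem, a simple ring with a polynomial identity is finite-dimensional over its center. So $R$ satisfies no polynomial identity, and $D$ is infinite-dimensional over its center.

Let $L$ be a central subfield of $D$, and put $W=\Span_L\{1,e,t\}$. Then $\dim_LW^n\leq\exp(\sqrt n\log n)$ for large $n$. Every finite subset of $D$ has a common left denominator in $R$, so Lemma \ref{amen} shows that every non-zero right $D$-module is exhaustively amenable. Common right denominators give the same conclusion for left modules.

It remains to count the examples. At each step of the proof of Proposition \ref{limit}, both some depth $m$ and the depth $m+3$ are allowed. Fix all other choices as functions of the preceding ones. We obtain a triple $(D,e,t)$ for every infinite binary sequence.

Suppose that two sequences first differ at the step leaving $\mathcal S_i$. In both resulting rings, the indeterminate $u_m$ of $\mathcal S_i$ is given by the same polynomial in $e$ and $t$ over $\Fp$. By Proposition \ref{absorb}(3),
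$$[u_m,(\ad\,t)^3u_m]=1$$
if the depth was $m$. If the depth was $m+3$, this commutator is $[u_m,u_{m+3}]=0$. Thus different sequences give pairs $(e,t)$ with different relations. A countable ring contains only countably many pairs, so there are $2^{\aleph_0}$ isomorphism classes among the rings $D$.
\end{proof}

\section{Free subalgebras}\label{sec:free}

Makar-Limanov's method for finding free subalgebras in skew rational function fields (see \cite{ML,BR}) relies on a linear equation having no solution in the coefficient field. Our coefficient ring is linearly closed, so we argue from local finiteness instead.

\begin{proof}[Proof of Theorem \ref{free}]
Every cyclic submodule of the left $R$-module $D/R$ is finite-dimensional over $E$. By Lemma \ref{closed}(1), $D/R$ is semisimple. The class of $t^{-1}$ is non-zero and is annihilated by $t$. Hence there is an $R$-homomorphism
$$\chi\colon D/R\longrightarrow R/Rt=E\qquad\text{with}\qquad\chi(t^{-1}+R)=1.$$
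For $h$ in the free algebra $K\langle x,y\rangle$, put
$$I(h)=\chi\big(h(t^{-1},t^{-1}e)\,t^{-1}+R\big).$$
The map $I$ is $K$-linear, and
\begin{equation}\label{integrals}
I(1)=1,\qquad\delta I(xh)=I(h),\qquad\delta I(yh)=eI(h).
\end{equation}
It is enough to prove that $I$ is injective.

Suppose that $h\neq0$ has minimal degree subject to $I(h)=0$. Write $h=\lambda+xh_1+yh_2$ with $\lambda\in K$. Since $I(1)=1$, the polynomials $h_1$ and $h_2$ are not both zero. Differentiating gives
$$I(h_1)+eI(h_2)=0.$$
If $I(h_2)=0$, then also $I(h_1)=0$, contrary to minimality. Therefore $e=-I(h_1)I(h_2)^{-1}$.

Let $E'$ be the $K$-algebra generated by the elements $I(w)$, where $w$ runs over the monomials of length less than $\deg h$. It is a finite-dimensional division algebra, so it contains $e$. By \eqref{integrals}, it is then $\delta$-stable. Hence $E'\supseteq\langle e\rangle_\delta=E$, contradicting $\dim_KE=\infty$.
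\end{proof}

\begin{rem}
Positive characteristic is essential to our argument, since Corollary \ref{solve} needs each stage to be finite-dimensional over a central field. We do not settle whether an infinite-dimensional affine division algebra of characteristic zero can be amenable. Nor do we settle whether an amenable one can be algebraic, or can itself have subexponential growth.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bar1} L.~Bartholdi, \emph{On amenability of group algebras, I}, Israel J. Math. \textbf{168} (2008), 153--165.

\bibitem{Bar2} L.~Bartholdi, \emph{On extensive amenability of algebras}, arXiv:2610.00364.

\bibitem{BB} V.~V.~Bavula and N.~Blacher, \emph{On minimal noncommutative rings}, arXiv:2608.09370.

\bibitem{BG} J.~P.~Bell and B.~Greenfeld, \emph{Amenability of monomial algebras, minimal subshifts and free subalgebras}, arXiv preprint, 2022.

\bibitem{BR} J.~P.~Bell and D.~Rogalski, \emph{Free subalgebras of quotient rings of Ore extensions}, Algebra Number Theory \textbf{6} (2012), 1349--1367.

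\bibitem{Coz} J.~H.~Cozzens, \emph{Homological properties of the ring of differential polynomials}, Bull. Amer. Math. Soc. \textbf{76} (1970), 75--79.

\bibitem{Elek} G.~Elek, \emph{The amenability and non-amenability of skew fields}, Proc. Amer. Math. Soc. \textbf{134} (2006), 637--644.

\bibitem{GL} K.~R.~Goodearl and E.~S.~Letzter, \emph{Skew fields not finitely generated as algebras}, arXiv:2604.18480.

\bibitem{Gromov} M.~Gromov, \emph{Entropy and isoperimetry for linear and non-linear group actions}, Groups Geom. Dyn. \textbf{2} (2008), 499--593.

\bibitem{Hall} P.~Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) \textbf{4} (1954), 419--436.

\bibitem{JM} K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. (2) \textbf{178} (2013), 775--787.

\bibitem{ML} L.~Makar-Limanov, \emph{The skew field of fractions of the Weyl algebra contains a free noncommutative subalgebra}, Comm. Algebra \textbf{11} (1983), 2003--2006.

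\bibitem{Kurosh} OpenAI, \emph{A counterexample to Kurosh's division-ring problem}, preprint, 2026, github.com/openai/math.

\bibitem{RS} R.~Resco and L.~W.~Small, \emph{Affine Noetherian algebras and extensions of the base field}, Bull. London Math. Soc. \textbf{25} (1993), 549--552.

\bibitem{Smith} M.~K.~Smith, \emph{Universal enveloping algebras with subexponential but not polynomially bounded growth}, Proc. Amer. Math. Soc. \textbf{60} (1976), 22--24.

\end{thebibliography}

\end{document}
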